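\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{invariant}{Invariant}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\res}{\operatorname{res}}

\title{Adaptive Out-Orientations with Almost Constant\\ Worst-Case Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that orients a fully dynamic graph with maximum out-degree $O(\alpha)$, where $\alpha$ is the current arboricity, and flips at most $2^{O((\log^* n)^3)}$ edges in every single update. This function grows more slowly than any fixed iterate of the logarithm. The worst-case update time is $O(\log^4 n\log\alpha)$.

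At this out-degree, the algorithm of Christiansen, Holm, van der Hoog, Rotenberg and Schwiegelshohn flips $O(\log^2 n\log\alpha)$ edges per update. The recent iterated-logarithmic bounds are amortized, offline, or lose an additive $\log n$ in the out-degree. Dhulipala and Gowda showed that $\Omega(2^{\log^* n})$ flips are necessary, so the optimal worst-case recourse is $2^{(\log^* n)^{\Theta(1)}}$. We obtain the same upper bounds for decomposing a dynamic graph into $O(\alpha)$ forests.
\end{abstract}

\section{Introduction}

A graph of arboricity $\alpha$ can be oriented so that every vertex has at most $\alpha$ out-edges. Many dynamic algorithms for sparse graphs keep such an orientation, up to a constant factor, and store each edge at its tail. Every flip of an edge is then an additional update for the structure built on top. The number of flips per update, called the \emph{recourse}, is therefore a basic measure of an orientation algorithm.

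Christiansen, Holm, van der Hoog, Rotenberg and Schwiegelshohn~\cite{CHHRS} (see also the merged version~\cite{CCH}) maintain out-degree $O(\alpha)$ for the current arboricity, deterministically, with worst-case recourse $O(\log^2 n\log\alpha)$. Amortized recourse has since been brought down to iterated logarithms~\cite{HW,Dhu,DENS}, and a lower bound of $\Omega(2^{\log^* n})$ has been proved~\cite{DG}. The authors of~\cite{DG} ask to close the remaining gap, in particular in the worst case, and to understand the adaptive setting.

\begin{question}
How many flips per update does an online algorithm need, in the worst case, to keep every out-degree proportional to the current arboricity?
\end{question}

\subsection{Our Contribution}

We determine the answer up to a polynomial in the exponent.

\begin{theorem}\label{thm:main}
Let $G$ be an initially empty graph on $n$ vertices, subject to edge insertions and deletions. There is a deterministic algorithm that explicitly maintains an orientation of $G$ such that, with $\alpha$ the current arboricity:
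\begin{enumerate}
\item after every update, every out-degree is $O(\alpha)$;
\item every update flips at most $2^{O((\log^* n)^3)}$ edges;
\item every update takes $O(\log^4 n\log\alpha)$ time.
\end{enumerate}
All hidden constants are absolute, and no bound on $\alpha$ is needed in advance.
\end{theorem}

Table~\ref{tab} compares this with earlier work. The improvement is in the recourse: our update time exceeds that of~\cite{CHHRS} by a factor $\log n$, and we use $n^2\log^{O(1)} n$ space. We do not reach recourse $2^{O(\log^* n)}$, which would match the lower bound up to a constant in the exponent.

\subparagraph{Arboricity Decomposition}
Theorem~\ref{thm:main} yields a partition of the edges into $O(\alpha)$ forests in which $2^{O((\log^* n)^3)}$ edges change forest per update (Corollary~\ref{cor:forests}).

\subsection{Related Work}

\paragraph{Amortized and offline recourse.}
Write $\alpha_{\max}$ for a fixed bound on the arboricity. Brodal and Fagerberg~\cite{BF} obtained out-degree $O(\alpha_{\max})$ with $O(\log n)$ amortized flips. Hiken and Wein~\cite{HW} proved the bound $O(\alpha_{\max}\log\log n)$ on the flips, and Dhulipala~\cite{Dhu} proved $O(\log\log n)$. Marques Domingues, Erman, Nguyen and Solomon~\cite{DENS} obtained out-degree $C_k\alpha_{\max}$ with $C_k\log^{(k)}n$ amortized flips, where $C_k=2^{2^{O(k)}}$. Their bound holds for each single update if the whole sequence is known in advance. Dhulipala and Gowda~\cite{DG} proved that any constant out-degree requires $\Omega(2^{\log^* n})$ amortized flips, even offline and on forests.

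\paragraph{Worst-case recourse.}
Kopelowitz, Krauthgamer, Porat and Solomon~\cite{KKPS} gave the first worst-case bounds. Their out-degree has an additive $\log n$, as do those of Berglin and Brodal~\cite{BB} and of the online algorithms in~\cite{DENS}. Christiansen and Rotenberg~\cite{CR} avoid this term, with an update time polynomial in $\alpha$ and $\log n$. The polynomial dependence on $\alpha$ was removed in~\cite{CHHRS,CCH}. For forests, out-degree $2$ is possible in $O(\log n)$ time~\cite{CR}. For insertion-only forests, out-degree $3$ is possible with $O(\log\log n)$ flips with high probability~\cite{BKKPS}.

\begin{table}[h]
\centering\small
\begin{tabular}{l|l|l|l}
\textbf{Out-degree} & \textbf{Flips per update} & \textbf{Guarantee} & \textbf{Source}\\ \hline\hline
$O_k(\alpha_{\max})$ & $O_k(\log^{(k)}n)$ & amortized, or offline & \cite{DENS}\\
$O(\alpha_{\max}+\log n)$ & $O(\log n)$ & worst case & \cite{BB}\\
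$O_k(\alpha_{\max}+\log n)$ & $O_k(\min\{\alpha_{\max},\log n\}+\log^{(k)}n)$ & worst case & \cite{DENS}\\
$O(\alpha)$ & $O(\log^2 n\log\alpha)$ & worst case & \cite{CHHRS,CCH}\\ \hline
$O(\alpha)$ & $2^{O((\log^* n)^3)}$ & worst case & Thm.~\ref{thm:main}\\ \hline
$O(1)$, forests & $\Omega(2^{\log^* n})$ & lower bound & \cite{DG}
\end{tabular}
\caption{Recourse of deterministic orientation algorithms. Here $\alpha$ is the current arboricity and $k$ is any fixed integer.}\label{tab}
\end{table}

\subsection{Preliminaries}

Graphs are simple, logarithms are binary, and $\log\alpha$ stands for $\max\{1,\log\alpha\}$. We work on a word RAM and assume that $n$ is sufficiently large. An edge that is deleted and inserted again counts as a new edge. The maximum subgraph density is $\rho=\max_S|E(S)|/|S|$, and $\rho\le\alpha\le\lceil2\rho\rceil$. We use two known algorithms as black boxes.

\begin{theorem}[\cite{CHHRS,CCH}]\label{thm:ref}
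An orientation with out-degree $O(\alpha)$ can be maintained deterministically with $O(\log^3n\log\alpha)$ time and $O(\log^2n\log\alpha)$ flips per update, in the worst case.
\end{theorem}

A \emph{fractional orientation} divides each edge between its endpoints, and the \emph{load} of a vertex is the total it receives. It is \emph{locally fair} if an endpoint receives part of an edge only when its load is at most that of the other endpoint.

\begin{theorem}[\cite{CHR}, building on \cite{DCS,CCH}]\label{thm:local}
Locally fair orientations exist. They all give a vertex $v$ the same load $\rho^*(v)$, its \emph{local density}, and $\max_v\rho^*(v)=\rho$. Values $g(v)\in[\rho^*(v)/2,\,2\rho^*(v)]$ can be maintained deterministically in $O(\log^4n)$ worst-case update time.
\end{theorem}

\section{Overview of techniques}

\paragraph{From copies to few flips.}
As in~\cite{SW,CHHRS}, we replace each edge by copies that are held by its endpoints. A vertex with too many copies passes one to a neighbor, which may have to do the same. Such a chain moves only copies, and real flips happen only at its last vertex. An update starts few chains, so it causes few flips.

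For the real orientation to keep up with the copies, chains must end regularly at every vertex that they visit often. We end a chain by \emph{destroying} the travelling copy. Each vertex has a clock that ticks after $\Theta(\alpha)$ destructions have been charged to it. We arrange that an edge loses one copy per alternation of the clocks of its endpoints.

\paragraph{Replacing the destroyed copies.}
In the background we run the algorithm of Theorem~\ref{thm:ref} and record its history. At a tick, a vertex names two past times and adds copies to the $O(\alpha)$ edges that left it at those times. If both endpoints of an edge name the same time during its life, then one of them refills the edge. Section~\ref{sec:struc} shows how vertices can name times, each looking only at its own clock, so that any two alternating clocks agree often.

\paragraph{Origins.}
Alternation is also the resource behind the lower bound of~\cite{DG}, which grew out of a lower bound in differential privacy~\cite{CLNSS}. Our rule shrinks the domain by replacing points with heights of common ancestors. This step is familiar from deterministic coin tossing~\cite{CV} and from private interior-point algorithms~\cite{BNSV,KLMNS}, and it is related to the recursion on depth in~\cite{DENS}. The main difficulty here is that one clock may tick arbitrarily often between two ticks of the other. For this we use an online variant of stabbing interval chains, a problem studied by Alon et al.~\cite{AKNSS}.

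\subsection{Parameterization of the Algorithm}\label{sec:param}

Until Section~\ref{sec:adaptive}, we are given a bound $\delta\ge1$ on $\rho$, and there are $O(n^2)$ updates. We call the orientation of Theorem~\ref{thm:ref} the \emph{reference orientation}, and let the integer $D=O(\delta)$ bound its out-degree. With $F$ taken from Theorem~\ref{thm:struc} for $N=n^3$, we set
\[
b=40F+164,\qquad q=160D,\qquad C=2b(q+3D).
\]
We write $c(e,v)$ for the number of copies of $e$ that its endpoint $v$ holds.

\begin{invariant}\label{inv:edge}
At all times, every edge $e=uv$ satisfies $b\le c(e,u)+c(e,v)\le2b$.
\end{invariant}

\begin{invariant}\label{inv:vertex}
Between updates, every vertex holds at most $C$ copies.
\end{invariant}

\section{A Structural Theorem}\label{sec:struc}

This section does not involve graphs. A \emph{time} is an element of $\{1,\dots,N\}$. A \emph{clock} is a sequence of times $p_1<p_2<\cdots$, its \emph{ticks}, revealed one by one. The \emph{index} of the tick $p_x$ is $x$.

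\begin{theorem}\label{thm:struc}
For every $N\ge4$ there are an integer $F=2^{O((\log^*N)^3)}$ and a deterministic online rule with the following properties. At each tick of a clock, the rule spends $\log^{2+o(1)}N$ time and \emph{reports} at most two times, neither later than the tick.

Suppose that $z_1<\dots<z_m$ and that each of two clocks ticks in every interval $[z_i,z_{i+1})$. For each clock, take the multiset of times in $[z_1,z_m]$ that it reports at its ticks in $[z_1,z_m]$. Then the intersection of these two multisets has size at least $m/20-F$.
\end{theorem}

\subsection{Frames}

A \emph{block} of height $h$ is a set of integers $[a2^h,(a+1)2^h)$ with $a\ge0$ an integer. Let $\lambda(x,y)$ be the height of the smallest block that contains $x$ and $y$. Then
\begin{equation}\label{eq:ultra}
\lambda(x,z)=\max\{\lambda(x,y),\lambda(y,z)\}\qquad\text{for }x\le y\le z.
\end{equation}
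Let $n_0=N$, let $n_{j+1}$ be the number of bits of $n_j$, and let $d$ be the first index with $n_d\le2$. Thus $d=\Theta(\log^*N)$.

We define certain non-decreasing maps from times to $\{0,\dots,n_j\}$, called \emph{frames of depth $j$}. The only frame of depth $0$ is the identity. A frame $\psi$ of depth $j<d$ and a time $a$, the \emph{anchor}, give two frames of depth $j+1$:
\[
\RR_a\psi(t)=\lambda\bigl(\psi(a),\psi(\max\{a,t\})\bigr),\qquad
\LL_a\psi(t)=n_{j+1}-\lambda\bigl(\psi(\min\{a,t\}),\psi(a)\bigr).
\]
A \emph{cell} of a frame is a maximal interval on which it is constant. Times that lie in different cells of $\RR_a\psi$ or $\LL_a\psi$ lie in different cells of $\psi$. By~\eqref{eq:ultra}, anchors can be moved:
\begin{equation}\label{eq:anchor}
\begin{aligned}
a\le l\ \text{ and }\ \RR_a\psi(l)<\RR_a\psi(t)\quad&\Longrightarrow\quad\RR_l\psi(t)=\RR_a\psi(t),\\
r\le a\ \text{ and }\ \LL_a\psi(t)<\LL_a\psi(r)\quad&\Longrightarrow\quad\LL_r\psi(t)=\LL_a\psi(t).
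\end{aligned}
\end{equation}

A sequence of times $l_0<\dots<l_d<r_d<\dots<r_0$ \emph{generates} at most $2^j$ frames of depth $j$, namely those whose $i$th operator is $\RR_{l_i}$ or $\LL_{r_i}$ for $i=1,\dots,j$.

\begin{lemma}\label{lem:generate}
If a frame $\psi$ of depth $j$ is strictly increasing along such a sequence, then some generated frame of depth $j$ agrees with $\psi$ at all $t$ with $\psi(l_d)<\psi(t)<\psi(r_d)$.
\end{lemma}

\begin{proof}
Let $\psi_0,\dots,\psi_j=\psi$ be the frames in the construction of $\psi$. Let $\chi_0,\dots,\chi_j$ be the generated frames with the same pattern of $\RR$ and $\LL$. We show by induction that $\chi_i(t)=\psi_i(t)$ whenever $\psi(l_i)<\psi(t)<\psi(r_i)$. This is trivial for $i=0$.

Suppose $\psi_i=\RR_a\psi_{i-1}$; the other case is symmetric. By induction, $\chi_{i-1}$ and $\psi_{i-1}$ agree at $l_i$ and at $t$, so $\chi_i(t)=\RR_{l_i}\psi_{i-1}(t)$. We also have $\psi_i(l_{i-1})<\psi_i(l_i)<\psi_i(t)$. The first inequality gives $a<l_i$, and the second lets us apply~\eqref{eq:anchor}.
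\end{proof}

\subsection{Guessing the anchors}

The next lemma lets a clock find a suitable generating sequence by trying one candidate per step.

\begin{lemma}\label{lem:stab}
For every $s\ge2$ there are $k=2^{O(s^2+s\log^*N)}$ and a partial map $T$ that sends an integer $y\le N$ to an increasing $s$-tuple in $\{1,\dots,y\}$, computable in $O(s+\log N)$ time, with the following property. For all \emph{marks} $1\le c_1<\dots<c_k\le N$ there is a $y\le c_k$ such that $T(y)=(y_1,\dots,y_s)$ is defined and every interval $[y_i,y_{i+1})$ contains a mark.
\end{lemma}

\begin{proof}
Fix a prefix-free code for a direction (left or right) together with integers $1\le f_1<\dots<f_s$, of length at most $7s\log f_s$. Doubling all bits and adding two-bit separators gives such a code. To compute $T(y)$, read a codeword from $y$, starting at the least significant bit. If the direction is left, the entries of $T(y)$ are the numbers $\lfloor y/2^{f_i}\rfloor2^{f_i}$. If it is right, they are the numbers $(\lfloor x/2^{f_i}\rfloor+1)2^{f_i}$, where $x=y-2^{f_s}$. If this does not produce $s$ distinct numbers in $\{1,\dots,y\}$, then $T(y)$ is undefined.

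Let $u=49s^2+s\log^*N+2$ and $k=4^u$. In the binary trie of the marks, some mark $c$ has at least $2u$ branching ancestors. So there are blocks $B_1,\dots,B_u$ of heights $e_1<\dots<e_u\le\log N$, all on the same side of $c$, such that each contains a mark and is the sibling of a block containing $c$.

We claim that $e_i\ge7s\log e_{i+s}$ for some $i<u-s$. Otherwise, for $49s^2<i<u-s$ we have $e_i\ge49s^2$ and $e_{i+s}>2^{e_i/(7s)}\ge2^{\sqrt{e_i}}$. The numbers $\xi_i=\sqrt{e_i}/4\ge2$ then satisfy $\xi_{i+s}\ge2^{\xi_i}$. Applying this $\log^*N$ times contradicts $e_u\le\log N$.

Take such an $i$, and encode the side of the blocks together with $e_{i+1},\dots,e_{i+s}$. The codeword has at most $e_i$ bits. Hence the left half of the parent of $B_i$ contains a number $x$ whose low bits spell it. Note that $x$ and $c$ lie in the same block of every height above $e_i$.

If the blocks are to the left of $c$, let $y=x<c$. The entries of $T(y)$ are then the integers that immediately follow the blocks $B_{i+1},\dots,B_{i+s}$. If the blocks are to the right, let $y=x+2^{e_{i+s}}$. The entries are then the first integers of these blocks, and $y\in B_{i+s}$ precedes the mark in $B_{i+s+1}$. In both cases, each interval $[y_a,y_{a+1})$ contains one of the blocks.
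\end{proof}

\subsection{The rule}

Take $k$ and $T$ from Lemma~\ref{lem:stab} with $s=10d+6$, and set
\[
K=128\,d\,2^d(k+4)=2^{O(d^2)},\qquad w_j=K^{d+1-j}\quad(0\le j\le d+1),\qquad F=Kw_0=2^{O(d^3)}.
\]

\paragraph{Results.}
A \emph{$j$-window} is a set of $w_j$ consecutive ticks. Let $W$ be a $j$-window with first tick $l$ and last tick $r$, and let $\psi$ be a frame of depth $j$ with $\psi(l)<\psi(r)$. Take the smallest block containing $\psi(l)$ and $\psi(r)$, and let $\tau\in(l,r]$ be the first time that $\psi$ maps to its upper half. The \emph{result} $\res(W,\psi)$ is defined as follows.
\begin{enumerate}
\item If fewer than $w_{j+1}$ ticks of $W$ are at or after $\tau$, it is $\res(W',\RR_l\psi)$, where $W'$ consists of the last $w_{j+1}$ ticks of $W$.
\item If fewer than $w_{j+1}$ ticks of $W$ are before $\tau$, it is $\res(W',\LL_r\psi)$, where $W'$ consists of the first $w_{j+1}$ ticks of $W$.
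\item Otherwise it is the pair $(W,\tau)$.
\end{enumerate}
The first two cases exclude each other, and in both the new frame is non-constant on $W'$. At depth $d$ the third case always applies. The result depends only on the restriction of $\psi$ to $[l,r]$. To \emph{report} a result $(W,\tau)$ means to report $\tau$.

\paragraph{The first report.}
At every tick of index at least $w_0$, we report $\res(W,\mathrm{id})$, where $W$ is the $0$-window that ends at this tick.

\paragraph{The second report.}
The second report is shared by processes $1,\dots,d$. Process $j$ has a queue of results, and it removes and reports one of them at every tick whose index is $j$ modulo $d$.

Let $A=w_{j-1}/2$. A cell of a frame $\psi$ of depth $j$ is \emph{big} if it contains at least $A$ ticks. A $j$-window is \emph{critical} for a big cell if it has ticks both inside and outside the cell. A big cell has fewer than $2w_j$ critical windows. It is \emph{cleared} once process $j$ has queued $\res(W,\psi)$ for all of them.

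\emph{Step $y$} of process $j$ takes place at the tick $p_{yA}$. A big cell is \emph{ripe} at step $y$ if all its ticks have index below $(y-1)A$. Its critical windows are then complete. If $T(y)=(y_1,\dots,y_s)$ is defined, the step forms the sequence of the $2d+2$ times
\[
p_{y_1A},\ p_{y_6A},\ p_{y_{11}A},\ \dots,\ p_{y_sA}.
\]
It clears all ripe big cells of all frames of depth $j$ that this sequence generates. A process never queues the same result twice.

\begin{lemma}\label{lem:clear}
After each step of process $j$, every frame of depth $j$ has fewer than $k$ ripe big cells that are not cleared. Every result queued in step $y$ is reported by the tick $p_{(y+1)A}$.
\end{lemma}

\begin{proof}
Suppose that $\psi$ has $k$ such cells after step $y$. Each contains a tick $p_{cA}$ with $c<y$, and we take one such $c$ per cell as a mark. Lemma~\ref{lem:stab} gives an earlier step $y'$. In the sequence $l_0<\dots<l_d<r_d<\dots<r_0$ of that step, every half-open interval between consecutive members contains five marked ticks. These lie in distinct cells, so $\psi$ is strictly increasing along the sequence.

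Let $X_1,\dots,X_5$ be the cells of five marked ticks in $[l_d,r_d)$, in order. By Lemma~\ref{lem:generate}, a generated frame $\chi$ agrees with $\psi$ from the start of $X_2$ to the end of $X_4$. So $X_3$ is a big cell of $\chi$. Since $X_2$ and $X_4$ contain at least $A\ge w_j$ ticks each, the critical windows of $X_3$ have the same results under $\chi$ and $\psi$. The mark of $X_4$ is at most $y'-1$, so $X_3$ is ripe at step $y'$. Hence it was cleared in that step, a contradiction.

The last ticks of two big cells differ in index by at least $A$. So at most one big cell of a frame becomes ripe per step, and each generated frame has at most $k$ cells left to clear. A step therefore queues at most $2^j\cdot k\cdot2w_j\le A/d$ results, and these are reported during the next $A$ ticks.
\end{proof}

\begin{corollary}\label{cor:clear}
Let $\psi$ be a frame of depth $j\ge1$ and let $p_x$ be a tick. Among the windows that end by $p_x$ and are critical for a big cell of $\psi$, all but $2(k+4)w_j$ have had their result reported by the tick $p_x$.
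\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:clear} to step $\lfloor x/A\rfloor-1$. (If there is no such step, regard no cell as ripe.) A big cell that starts by $p_x$ and is not ripe at that step contains one of the last $3A$ ticks up to $p_x$. There are at most four such cells.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:struc}}

We construct a multiset of times that depends only on $z_1,\dots,z_m$. We show that it is large and that each of the two clocks reports most of it. For an interval $J$, let $|J|$ be the number of the $z_i$ in $J$. Each clock has at least $|J|-1$ ticks in $J$.

\subparagraph{Runs.}
A \emph{run} of depth $j$ is a pair $(\psi,I)$ of a frame of depth $j$ and an interval. We build a tree of runs with root $(\mathrm{id},[z_1,z_m])$. Runs of depth $d$ have no children and contribute nothing to the multiset.

Consider a run $(\psi,I)$ of depth $j<d$. For a block $B\subseteq[0,2^{n_{j+1}})$, let $I(B)=\{t\in I:\psi(t)\in B\}$. Call $B$ \emph{heavy} if $|I(B)|>w_j$, and \emph{light} otherwise. The heavy blocks form a rooted tree, possibly empty. A \emph{fork} is a block with two heavy halves. Let $\beta$ be the number of forks. The tree has at most $\beta+1$ leaves, and cutting both edges below every fork leaves at most $2\beta+1$ paths.

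Take such a path, with top block $B^+$ and bottom block $B^-$, and write $I(B^-)=[a,a']$. It gives the run a \emph{right child} and a \emph{left child}:
\[
\bigl(\RR_a\psi,\ \{t\in I(B^+):t>a'\}\bigr)\qquad\text{and}\qquad\bigl(\LL_{a'}\psi,\ \{t\in I(B^+):t<a\}\bigr).
\]
Within their intervals, the cells of these two children are exactly the non-empty sets $I(B)$ for which $B$ is the light half of a block on the path above $B^-$. In particular, runs of the same depth have disjoint intervals.

Now let $B$ be a block with lower half $B_0$ and upper half $B_1$, at least one of them heavy. Put $x_B=\min\{|I(B_0)|,|I(B_1)|,w_j\}$. If $x_B\ge4w_{j+1}$, then $B$ \emph{contributes} the time $\tau_B=\min I(B_1)$ with multiplicity $\lceil x_B/2\rceil$. Let $M$ be the total multiplicity over all runs.

\subparagraph{The multiset is large.}
Define the \emph{size} of a run $(\psi,I)$ of depth $j$ as the sum of $\min\{|X\cap I|,4w_j\}$ over the cells $X$ of $\psi$. The root has size $m$. A run of depth $d$ has at most three cells, and hence size at most $12w_d$.

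Let a run of depth $j<d$ contribute $\mu$ in total. If it has no heavy block, its size is at most $w_j$. Otherwise, each of its cells belongs to a leaf of the heavy tree or to a light half hanging off a path. A leaf is a single value or has two light halves, so it accounts for size at most $4w_j$. A hanging half with $x$ of the $z_i$ adds $\min\{x,4w_{j+1}\}$ to the size of a child, and if $x\ge4w_{j+1}$ then its parent block contributes at least $x/2$. Each fork contributes $w_j/2$. Therefore
\[
\text{size}\le8\mu+4w_j+\text{total size of the children},\qquad
\text{number of children}\le4\beta+2\le\frac{8\mu}{w_j}+2.
\]
Let $Y$ be the sum of $w_j$ over all runs, where $j$ is the depth of the run. The second inequality gives $Y-w_0\le(8M+2Y)/K$, and the first gives $m\le8M+12Y$. Hence
\begin{equation}\label{eq:count}
Y\le2w_0+16M/K\qquad\text{and}\qquad m\le10M+24w_0.
\end{equation}

\subparagraph{Contributions are results.}
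Fix one of the two clocks, and let $B$ contribute in a run $(\psi,I)$ of depth $j$. One of the intervals $I(B_0)$, $I(B_1)$ contains at least $w_j$ ticks, and the other at least $x_B-1$. For each $i$ with $w_{j+1}\le i\le x_B-w_{j+1}$, take the $j$-window $W$ with $i$ ticks in the latter interval and $w_j-i$ in the former. Then $\res(W,\psi)=(W,\tau_B)$. There are at least $\lceil x_B/2\rceil$ such windows, and each determines its run and the block $B$. We thus obtain $M$ distinct \emph{target} results, one for each element of the multiset.

\subparagraph{Most targets are reported.}
Let $(\psi',I')$ be a child of a run $(\psi,I)$ of depth $j$. Let $W'\subseteq I'$ be a $(j+1)$-window on which $\psi'$ is non-constant, and suppose that $W'$ is not critical for any big cell of $\psi'$. We claim that $\res(W,\psi)=\res(W',\psi')$ for some $j$-window $W\subseteq I$.

We treat a right child, so $\psi'=\RR_a\psi$; left children are symmetric. Let $l'$ and $r$ be the first and last ticks of $W'$. Let $W$ be the $j$-window that ends at $r$, and let $l$ be its first tick. The interval $[a,a']$ precedes $I'$ and contains at least $w_j$ ticks. So $W$ exists, $l\ge a$, and $W\subseteq I$.

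If $\psi'(l)=\psi'(l')$, then the cell of $l'$ contains at least $w_j-w_{j+1}\ge w_j/2$ ticks, and $W'$ is critical for it. So $\psi'(l)<\psi'(l')$, and~\eqref{eq:anchor} shows that $\RR_l\psi=\psi'$ on $[l',r]$. In particular $\lambda(\psi(l),\psi(l'))<\lambda(\psi(l),\psi(r))$. The time $\tau$ in the definition of $\res(W,\psi)$ is therefore later than $l'$. The first case of that definition applies, which proves the claim.

Apply the claim repeatedly, moving towards the root. Every target is then the result of a $0$-window in $[z_1,z_m]$, or of a critical window in some run. Targets of the first kind appear as first reports. By Corollary~\ref{cor:clear}, at most $2(k+4)Y$ targets of the second kind are unreported at time $z_m$. No result is reported before its window is complete, so all these reports take place in $[z_1,z_m]$.

\subparagraph{Time and conclusion.}
Each clock misses at most $2(k+4)Y$ elements of the multiset. By~\eqref{eq:count} and the choice of $K$, the intersection has size at least
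\[
M-4(k+4)Y\ \ge\ M/2-8(k+4)w_0\ \ge\ m/20-F.
\]
We store a frame by its anchors. A frame of positive depth has $O(\log N)$ cells, which we find by binary search. A result is computed with $O(d)$ binary searches, and each process keeps its earlier results in a balanced search tree. A tick thus takes $2^{O(d^3)}\log^2N=\log^{2+o(1)}N$ time. \qed

\section{An Algorithm for Maintaining the Invariants}\label{sec:alg}

\begin{theorem}\label{thm:fixed}
Let an initially empty graph undergo $O(n^2)$ updates while $\rho\le\delta$, for a given $\delta\ge1$. We can deterministically maintain an orientation with out-degree $O(\delta)$, using $2^{O((\log^*n)^3)}$ flips and $O(\log^4n\log\alpha)$ time per update in the worst case.
\end{theorem}

We use the parameters of Section~\ref{sec:param}.

\subsection{Heights}

To keep chains short, we derive from the reference orientation a layering similar to the $H$-partition of Barenboim and Elkin~\cite{BE}. Each vertex stores its reference out-edges in \emph{slots} $1,\dots,D$. Set $m_0(v)=D$ for all $v$. An edge in slot $i$ of $u$ is \emph{active at level $j$} if $i\le m_j(u)$. If $v$ has $x$ reference in-edges that are active at level $j$, set
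\[
m_{j+1}(v)=\min\{D,\lfloor x/2\rfloor\}.
\]
By induction, $m_{j+1}(v)\le m_j(v)$. The number of active edges at least halves from each level to the next. So the \emph{height} $h(v)=\max\{j:m_j(v)=D\}$ is $O(\log n)$.

The \emph{key} of an edge at $v$ is the number of levels at which it is active if it is a reference in-edge of $v$, and $\infty$ otherwise.

\begin{lemma}\label{lem:height}
In any set of at least $3D$ edges incident to $v$, an edge $uv$ of minimum key at $v$ satisfies $h(u)<h(v)$. The keys can be maintained in $O(\log^2n)$ time per change of the reference orientation.
\end{lemma}

\begin{proof}
Let $j=h(v)$. Since $m_{j+1}(v)<D$, fewer than $2D$ reference in-edges of $v$ are active at level $j$. Also, $v$ has at most $D$ reference out-edges. So an edge $uv$ of minimum key lies in a slot of $u$ and is inactive at level $j$. This gives $m_j(u)<D$, that is, $h(u)<j$.

We apply the changes of an update by first emptying and then filling slots. Emptying or filling a slot directly changes the activity of one edge per level. A change of activity at level $j$ changes one value $m_{j+1}(v)$ by at most one, and hence causes at most one change of activity at level $j+1$. So there are at most $j+1$ changes at level $j$.
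\end{proof}

\subsection{The update procedure}

Every edge is either \emph{closed} or \emph{open} at exactly one endpoint, and it remembers the endpoint at which it was last opened. Every vertex has a counter, initially zero, and runs the rule of Theorem~\ref{thm:struc} on its own clock. The $t$th tick made by any vertex has time $t$. \emph{Snapshot $t$} is the reference orientation at the moment of that tick.

The output orientation is stored separately. An edge $e$ with tail $v$ in the output is \emph{weak} if $c(e,v)<b/4$.

\medskip\noindent\textsc{Open}$(v,e)$:
\begin{enumerate}
\item Increment the counter of $v$ and make $e$ open at $v$. Close the edge that $v$ opened $q$ calls ago, if it exists.
\item If the counter is odd, serve the next pending request of $v$, if any. To serve a request for an edge $f$, increment $c(f,v)$, provided that $f$ is present and has fewer than $2b$ copies.
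\item If the counter is even, flip ten weak out-edges of $v$, or all of them if there are fewer.
\item If the counter is a multiple of $q$, then $v$ ticks. For each reported time $\tau$, it issues $40$ requests for each of its out-edges in snapshot $\tau$.
\end{enumerate}
A tick issues at most $80D=q/2$ requests, so they are all served before the next tick of $v$.

\medskip\noindent\textsc{Chain}$(v)$: while $v$ holds more than $C$ copies, do the following.
\begin{enumerate}
\item Among the edges $e=uv$ that have $c(e,v)>0$ and are not open at $v$, take one of minimum key at $v$. Decrement $c(e,v)$.
\item If $e$ is open at $u$, increment $c(e,u)$ and set $v\gets u$.
\item Otherwise $e$ is closed, and the copy is \emph{destroyed}. Let $x$ be the endpoint at which $e$ was \emph{not} last opened, and call \textsc{Open}$(x,e)$. If the counter of $x$ is now even, stop. If it is odd, set $v\gets x$.
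\end{enumerate}

Every update is first applied to the reference orientation and the keys. A deletion then just removes the edge and its copies. To insert an edge $e$, we pick an endpoint $v_0$, give it $2b$ copies of $e$, and orient $e$ out of $v_0$. We call \textsc{Open}$(v_0,e)$, and then call \textsc{Chain}$(v_0)$ until $v_0$ holds at most $C$ copies.

\subsection{Proof of Theorem~\ref{thm:fixed}}

\subparagraph{Chains and recourse.}
By construction, no edge has more than $2b$ copies. At most $q$ edges are open at a vertex. So a vertex with more than $C=2b(q+3D)$ copies has more than $3D$ edges to choose from in step~1 of \textsc{Chain}. By Lemma~\ref{lem:height}, the height drops whenever the current vertex changes. An iteration that continues at the same vertex leaves its counter odd, so the next iteration moves on or stops. A chain therefore has $O(\log n)$ iterations.

An iteration removes a copy from the current vertex and adds at most one, at the next current vertex. An iteration that stops adds none. Hence a chain lowers the number of copies at $v_0$ and leaves no other vertex with more than $C$. An insertion needs at most $2b+1$ chains, after which Invariant~\ref{inv:vertex} holds.

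Only the last iteration of a chain can flip edges. So an update makes at most $10(2b+2)=2^{O((\log^*n)^3)}$ flips. It also makes $O(b\log n)$ ticks, so there are at most $N=n^3$ ticks in total.

\subparagraph{Invariant~\ref{inv:edge}.}
Suppose that the number of copies of $e$ falls to $b-1$. Consider the period since the last moment at which it was $2b$, and let $x$ copies of $e$ be destroyed in this period. These destructions open $e$ at alternating endpoints, and each requires $e$ to be closed. An endpoint closes $e$ only after $q$ further calls of \textsc{Open}, and it ticks in one of them. So between the destructions there are ticks $t_1<\dots<t_{x-1}$ that alternate between the endpoints.

Apply Theorem~\ref{thm:struc} with $z_i=t_{2i-1}$ and $m=\lfloor x/2\rfloor$. The endpoints report at least $m/20-F$ common times in $[z_1,z_m]$, counted with multiplicity. The edge $e$ is present in each of these snapshots, and its tail there issues $40$ requests for it. Only requests from the latest tick of each endpoint can still be pending, and they stem from at most four reports. Every request for $e$ that is served in the period adds a copy. The net loss of copies is therefore at most
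\[
x-40\,(m/20-F-4)\le40F+161<b,
\]
a contradiction.

\subparagraph{Out-degree.}
With respect to the output orientation, let
\[
\Psi(v)=\sum_{e\text{ out of }v}\max\{c(e,v),3b/4\}+\sum_{e\text{ into }v}c(e,v).
\]
Flipping a weak edge lowers $\Psi$ at its old tail by more than $b/2$. By Invariant~\ref{inv:edge}, the new tail holds more than $3b/4$ copies of the edge, so its potential does not change. Thus $\Psi(v)$ grows only when $v$ gains copies, and by at most one per copy.

Consider the end of an update and the last moment at which $v$ had no weak out-edge. A vertex never holds more than $C+2b+1$ copies, so $\Psi(v)\le3(C+2b+1)$ at that moment. Let $o$ be the number of later calls of \textsc{Open} at $v$. At least $(o-1)/2$ of them make the counter even, and each of those flips ten edges. At most $(o+1)/2$ of them serve a request.

Every other copy that $v$ gains belongs to an edge that is open at $v$, or is being inserted and opened at $v$. While $e$ is open at $v$, the value $c(e,v)\le2b$ does not decrease. So $v$ gains at most $2b(q+o)$ such copies. Altogether,
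\[
\Psi(v)\le3(C+2b+1)+2b(q+o)+\frac{o+1}{2}-5b\cdot\frac{o-1}{2}\le O(bD),
\]
because the coefficient of $o$ is negative. Hence $d^+(v)\le4\Psi(v)/(3b)=O(\delta)$.

\subparagraph{Time spent.}
The reference orientation and the keys take $O(\log^4n\log\alpha)$ time by Theorem~\ref{thm:ref} and Lemma~\ref{lem:height}. Each vertex keeps a list of its weak out-edges. It keeps the edges eligible in step~1 of \textsc{Chain} in $O(\log n)$ buckets by key, so a change costs $O(1)$ and finding a minimum costs $O(\log n)$.

Each slot keeps its history, stamped with the number of ticks so far. Requests are represented implicitly, by a pointer that visits each of the $D$ slots $40$ times per reported time. Serving a request is one search in a history. By Theorem~\ref{thm:struc}, each of the $O(b\log n)$ iterations takes $\log^{2+o(1)}n$ time, which is within the bound. \qed

\section{Adapting to the Current Arboricity}\label{sec:adaptive}

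We sort the edges into classes by local density and run Theorem~\ref{thm:fixed} on each class. For $e=uv$, write $\rho^*(e)=\min\{\rho^*(u),\rho^*(v)\}$ and $g(e)=\min\{g(u),g(v)\}$. A locally fair orientation gives $e$ only to endpoints of load $\rho^*(e)$. In particular, $\rho^*(e)\ge1/2$.

\begin{lemma}\label{lem:stable}
Let $G'=G-f$ for an edge $f$.
\begin{enumerate}
\item[(a)] We have $\rho^*_{G'}(v)\le\rho^*_G(v)$ for all $v$, and the differences sum to $1$.
\item[(b)] We have $\sum_{e\in E(G')}\log\bigl(\rho^*_G(e)/\rho^*_{G'}(e)\bigr)\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a threshold $\theta$, let $S=\{v:\rho^*_G(v)>\theta\}$ and $X=\{v\notin S:\rho^*_{G'}(v)>\theta\}$. In $G'$, the load of $X$ comes only from edges inside $X$ or between $X$ and $S$. In $G$, all these edges go entirely to $X$, so there are at most $\theta|X|$ of them. This forces $X=\emptyset$. The second statement holds because the loads sum to the number of edges.

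(b) Let $\varphi(x)=x\log x$ and $\Lambda(G)=\sum_v\varphi(\rho^*_G(v))=\sum_e\log\rho^*_G(e)$. A locally fair orientation gives each edge to endpoints at which $\varphi'$ is smallest. By convexity, it minimizes the sum of $\varphi$ over the loads, among all fractional orientations.

Extend a locally fair orientation of $G'$ by giving $f$ to an endpoint $v$ with $\rho^*_G(v)=\rho^*_G(f)$. By (a), we obtain
\[
\Lambda(G)-\Lambda(G')\le\varphi'(\rho^*_G(f)+1)\le\log(\rho^*_G(f)+1)+2\le\log\rho^*_G(f)+4.
\]
The sum in (b) equals $\Lambda(G)-\log\rho^*_G(f)-\Lambda(G')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that there are $O(n^2)$ updates. We maintain the estimates $g$ of Theorem~\ref{thm:local} and update them first. To \emph{label} an edge $e$ is to put it in class $j=\max\{0,\lceil\log2g(e)\rceil\}$. At that moment,
\begin{equation}\label{eq:label}
\rho^*(e)\le2^j<8\rho^*(e).
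\end{equation}
An edge of class $j$ is \emph{stale} if $g(e)<2^j/32$. A stale edge has $\rho^*(e)<2^j/16$, so its local density has more than halved since it was labeled. An edge that is not stale has $\rho^*(e)\ge2^j/64$.

We label every inserted edge. After each update we repeat the following seven times: if there is a stale edge, relabel one of the highest class. Class $j$ is oriented by Theorem~\ref{thm:fixed} with $\delta=2^j$.

\subparagraph{Correctness.}
Let $H$ be a densest subgraph of class $j$. All local densities in $H$ equal its density, since their maximum equals their average. Let $e$ be the edge of $H$ that was labeled last. At that moment $H\subseteq G$. By Lemma~\ref{lem:stable}(a) and~\eqref{eq:label}, the density of $H$ is at most $2^j$. So Theorem~\ref{thm:fixed} applies.

\subparagraph{Out-degree.}
We claim that after every update, each non-empty class $j$ has $2^j\le128\rho$. The out-degrees of the classes then sum to $O(\rho)=O(\alpha)$.

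Suppose that the claim fails for class $j$ after update $t$. Then the edges of this class are stale. Let $t_0<t$ be the last update after which no edge of class at least $j$ was stale, where $t_0=0$ denotes the start. Relabeling creates no stale edge. So updates $t_0+1,\dots,t$ make $7(t-t_0)$ relabelings, all of edges in classes at least $j$. We bound this number in two parts.

First consider relabelings of edges whose previous labeling took place by update $t_0$. At time $t_0$ these edges had $\rho^*(e)\ge2^j/64$. Their number is thus at most the total load, at time $t_0$, of the vertices with $\rho^*(v)\ge2^j/64$. Each of these vertices has lost at least half of its load by time $t$. By Lemma~\ref{lem:stable}(a), there are at most $2(t-t_0)$ such relabelings.

For every other relabeling, $\log\rho^*(e)$ has dropped by more than one since the previous labeling of $e$, which took place after update $t_0$. Insertions do not lower local densities. By Lemma~\ref{lem:stable}(b), there are at most $4(t-t_0)$ such relabelings. The total is less than $7(t-t_0)$, a contradiction.

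\subparagraph{Recourse and time.}
An update causes at most $15$ updates to the classes. Each vertex keeps its incident edges in buckets by class. The vertices $v$ with $g(v)<2^j/32$, where $j$ is the highest class at $v$, are kept in buckets by $j$. A change of $g(v)$ then costs $O(1)$ time, and finding and relabeling a highest stale edge costs $O(\log n)$ further time. The bounds follow from Theorems~\ref{thm:local} and~\ref{thm:fixed}.

\subparagraph{Long sequences.}
Divide the updates into periods of length $n^2$, and start an empty instance of the above in each period, initializing its arrays lazily. New edges go to the newest instance. Each update also moves one edge there from the previous instance, which is therefore empty when the period ends. At most two instances are in use at a time. Each sees $O(n^2)$ updates and holds a subgraph of $G$, so all bounds change by a constant factor.
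\end{proof}

\section{Applications}

\subsection{Dynamic arboricity decomposition}

We use the standard passage from orientations to forests; compare~\cite{CHHRS,DENS}.

\begin{corollary}\label{cor:forests}
A partition of a fully dynamic graph into $O(\alpha)$ forests, where $\alpha$ is the current arboricity, can be maintained deterministically so that each update takes $O(\log^4n\log\alpha)$ time and moves $2^{O((\log^*n)^3)}$ edges between forests.
\end{corollary}

\begin{proof}
Number the out-edges of each vertex $v$ by $1,\dots,d^+(v)$. When $v$ loses an out-edge, its last out-edge takes over the free number. Thus each flip or update changes $O(1)$ numbers.

Group the edges by their number and by whether the tail precedes the head in a fixed order of the vertices. Within a group, every vertex has at most one out-edge, so any cycle would be directed. The fixed order excludes directed cycles. Hence the $O(\alpha)$ groups are forests, and Theorem~\ref{thm:main} gives the bounds.
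\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AKNSS} N. Alon, H. Kaplan, G. Nivasch, M. Sharir, S. Smorodinsky. Weak $\varepsilon$-nets and interval chains. \emph{J. ACM} 55(6), 2008.
\bibitem{BE} L. Barenboim, M. Elkin. Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition. PODC 2008.
\bibitem{BKKPS} M. A. Bender, T. Kopelowitz, W. Kuszmaul, E. Porat, C. Stein. Incremental edge orientation in forests. ESA 2021.
\bibitem{BB} E. Berglin, G. S. Brodal. A simple greedy algorithm for dynamic graph orientation. ISAAC 2017.
\bibitem{BF} G. S. Brodal, R. Fagerberg. Dynamic representations of sparse graphs. WADS 1999.
\bibitem{BNSV} M. Bun, K. Nissim, U. Stemmer, S. Vadhan. Differentially private release and learning of threshold functions. FOCS 2015.
\bibitem{CCH} C. Chekuri, A. B. Christiansen, J. Holm, I. van der Hoog, K. Quanrud, E. Rotenberg, C. Schwiegelshohn. Adaptive out-orientations with applications. SODA 2024. arXiv:2310.18146.
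\bibitem{CHHRS} A. B. G. Christiansen, J. Holm, I. van der Hoog, E. Rotenberg, C. Schwiegelshohn. Adaptive out-orientations with applications. arXiv:2209.14087.
\bibitem{CHR} A. B. Christiansen, I. van der Hoog, E. Rotenberg. Local density and its distributed approximation. arXiv:2411.12694.
\bibitem{CR} A. B. G. Christiansen, E. Rotenberg. Fully-dynamic $\alpha+2$ arboricity decomposition and implicit colouring. ICALP 2022.
\bibitem{CLNSS} E. Cohen, X. Lyu, J. Nelson, T. Sarl\'os, U. Stemmer. \~Optimal differentially private learning of thresholds and quasi-concave optimization. STOC 2023.
\bibitem{CV} R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Information and Control} 70(1), 1986.
\bibitem{DCS} M. Danisch, T.-H. H. Chan, M. Sozio. Large scale density-friendly graph decomposition via convex programming. WWW 2017.
\bibitem{Dhu} L. Dhulipala. Dynamic graph orientation in $O(\log\log n)$ amortized time. arXiv:2612.09982.
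\bibitem{DG} L. Dhulipala, K. N. Gowda. Superconstant recourse lower bounds for dynamic edge orientation. arXiv:2612.27990.
\bibitem{HW} S. Hiken, N. Wein. Dynamic edge orientation on low-arboricity graphs: breaking the $\log n$ barrier. arXiv:2611.10161.
\bibitem{KLMNS} H. Kaplan, K. Ligett, Y. Mansour, M. Naor, U. Stemmer. Privately learning thresholds: closing the exponential gap. COLT 2020.
\bibitem{KKPS} T. Kopelowitz, R. Krauthgamer, E. Porat, S. Solomon. Orienting fully dynamic graphs with worst-case time bounds. ICALP 2014.
\bibitem{DENS} G. Marques Domingues, D. Erman, M. H. Nguyen, S. Solomon. Dynamic edge orientation in iterated logarithmic time. arXiv:2612.13679.
\bibitem{SW} S. Sawlani, J. Wang. Near-optimal fully dynamic densest subgraph. STOC 2020.
\end{thebibliography}

\end{document}
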